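\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Failure of backward uniqueness for hypoelliptic diffusions with real-analytic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Whether the present state of a diffusive system determines its past is a classical question in analysis, probability and control. For uniformly parabolic equations with regular coefficients it does. We show that for hypoelliptic equations it need not, even when all the coefficients are real-analytic in time and space. Kolmogorov's equation, perturbed by an arbitrarily small real-analytic potential, can have a nonzero solution with Gaussian decay that vanishes identically at time one. We also construct a time-homogeneous diffusion on a torus, with real-analytic vector fields satisfying H\"ormander's condition, for which two different initial laws become equal in finite time.
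\end{abstract}

\section{Introduction}

The backward uniqueness problem for an evolution equation asks whether two solutions that agree at a time $T$ must have agreed at all earlier times. For the Fokker--Planck equation of a diffusion process $Z$, the question is whether the law of $Z_T$ determines the law of $Z_0$. By duality, it is a question about the density of the range of the transition operator, which explains its role in control theory and in inverse problems.

The uniformly parabolic case has a long history. Backward uniqueness holds for all bounded lower order terms when the principal coefficients are sufficiently regular in time, see Lions and Malgrange \cite{LM} and Agmon and Nirenberg \cite{AN}. Miller \cite{Mi} showed that H\"older continuity in time is not enough.

Much less is known when the noise is degenerate. The basic model is the equation of Kolmogorov \cite{Ko}, to which we add a bounded potential:
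\begin{equation}\label{kolm}
\partial_t f+v\,\partial_x f=\partial_v^2 f+W(t,x,v)f,\qquad (x,v)\in\R^2 .
\end{equation}
Wang and Zhang \cite{WZ} proved backward uniqueness in $L^2$ for a class of equations of this type, provided that the coefficients do not depend on $x$. They suggested that this restriction is only technical \cite[Remark 2.2]{WZ}. Cao, Xu and Xu \cite{CXX} recently extended the theorem to coupled linear drifts under the same restriction, and they record the problem with fully variable coefficients as open.

The most favourable case for a positive answer is that of real-analytic coefficients. In the related problem of unique continuation for bracket-generating sums of squares, analyticity decides the matter: the property can fail with a $C^\infty$ potential (Bahouri \cite{Ba}), but it holds when the coefficients are analytic (Bony \cite{Bo}). Bony's argument rests on Holmgren's theorem, which gives no information across the characteristic hypersurface $\{t=T\}$.

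In this paper we prove that analyticity does not restore backward uniqueness. Our results are these.

\begin{itemize}
\item There is an arbitrarily small real potential $W$, jointly real-analytic in $(t,x,v)$ on a neighbourhood of $[0,1]\times\R^2$, for which \eqref{kolm} has a smooth solution with Gaussian decay such that $f(0,\cdot)\not\equiv0$ and $f(1,\cdot)\equiv0$, see Theorem \ref{th:kolm}. In particular, the restriction in \cite{WZ,CXX} cannot be removed, and it cannot be replaced by analyticity.

\item For the periodic version of the equation, every analytic potential can be approximated, in an analytic norm, by analytic potentials for which backward uniqueness fails on some time interval, see Theorem \ref{th:main} and Remark \ref{rem:dense}.

\item There is a stochastic differential equation on $\T^2$, with additive noise and a small real-analytic drift, for which two different initial laws give the same law at time $1$, see Theorem \ref{th:sde}.

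\item The same happens for a time-homogeneous generator $X_1^2+X_2^2+X_0$ on $\T^4$ whose vector fields are real-analytic and satisfy the parabolic H\"ormander condition. Its law need not depend analytically on time, and its generalized eigenfunctions are not complete, see Theorem \ref{th:aut}.
\end{itemize}

We now describe the difficulty and the way around it. Passing a solution along a sequence of waves of increasing frequency is the classical device of Pli\'s and Cohen, see \cite{Pl}, \cite[Section 13.6]{H2} and \cite{Mi}. There one cuts the waves off in time and reads the coefficients from the equation. The resulting perturbation is flat at the final time, so it cannot be analytic. An analytic potential cannot be switched off. Each of its Fourier components scatters all the later waves into neighbouring modes, which we call sidebands, and some of these decay much more slowly than the wave that produced them. (Leakage into less damped modes is also an obstacle in Rowan's construction \cite{Ro} of superexponential decay in infinite time.) This leakage has to be cancelled exactly, at infinitely many scales, by a single analytic function.

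We therefore use no cut-offs, and we identify the leakage by duality. A dangerous sideband stays small if its source is orthogonal to one solution of the adjoint equation. This solution is positive and is concentrated in a short window of time. Because the diffusion is degenerate, a wave of frequency $K$ can remain almost undamped for a time $K^{-2/3}$, and we let it overlap with its predecessor only during that time. We prove that the windows belonging to a given Fourier mode $m$ of the potential are then at least $|m|^{-2/3}$ apart. All the orthogonality conditions can thus be met by entire functions of time of exponential type $O(|m|^{2/3})$, with no loss in the estimates, and a contraction argument produces the potential and the solution together. Integrating each mode in its stable direction of time is the Lyapunov--Perron method, and measuring the resulting mismatch by an adjoint solution is in the spirit of Lin's method \cite{Lin}.

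Section 2 introduces the periodic equation, our two assumptions and the waves. In Section 3 we solve the sideband equations and locate the windows. Section 4 contains the interpolation result, Proposition \ref{prop:interp}. In Section 5 we carry out the fixed point argument and prove Theorem \ref{th:main}, from which the other results are deduced in Section 6. The separation of the windows is proved in the Appendix.

\section{Framework}

Let $\T=\R/2\pi\Z$ and write $z=(z_1,z_2)$ for a point of $\T^2$. For $m=(p,q)\in\Z^2$ we put
\[
|m|=|p|+|q|,\qquad e_m(z)=e^{i(pz_1+qz_2)},\qquad \mu_m(t)=pt+q .
\]
The vector field $D=t\,\partial_{z_1}+\partial_{z_2}$ satisfies $De_m=i\mu_m e_m$. We study the equation
\begin{equation}\label{eq}
\partial_t u=a(t)D^2u+V(t,z)u .
\end{equation}
For $a\equiv1$ this is \eqref{kolm} in the coordinates $z=(tv-x,v)$. Other choices of $a$ will be needed in Section 6.

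\medskip
\textbf{Assumption A}. The function $a$ is $C^\infty$ and strictly positive on $[0,1]$.
\medskip

We extend $a$ continuously to $\R$ by constants, and fix $\Lambda\ge1$ such that $\Lambda^{-1}\le a\le\Lambda$ and $|a(t)-a(s)|\le\Lambda|t-s|$ for all $s,t$.

Fix an arbitrary $R>0$. For an interval $I$, let $\mathcal A(I)$ be the space of series $f=\sum_m f_m(t)e_m$ with complex Borel coefficients such that
\[
\|f\|_I=\sum_{m\in\Z^2}e^{R|m|}\sup_{t\in I}|f_m(t)|<\infty .
\]
It is a Banach algebra, with $\|fg\|_I\le\|f\|_I\|g\|_I$. Each $f(t,\cdot)$ is holomorphic and bounded by $\|f\|_I$ on
\[
S_R=\{z\in\C^2:\ |\operatorname{Im}z_1|<R,\ |\operatorname{Im}z_2|<R\}.
\]
We omit the subscript when $I=[0,1]$. The potential $V$ will be a small perturbation of a given potential $V_0$.

\medskip
\textbf{Assumption V}. The function $V_0$ is real and $C^\infty$ on $[0,1]\times\T^2$, and $\|V_0\|<\infty$.
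\medskip

Let $\kappa\ge2^{45}$ be an integer, which will be chosen last. For $n\ge0$ define
\begin{gather*}
K_n=\kappa\,64^n,\qquad s_n=1-2^{-n},\qquad s_n'=s_n+K_n^{-2/3},\qquad I_n=[s_n,s_{n+1}'],\\
k_n=(K_n,-K_ns_n)\in\Z^2,\qquad \eta_n(t)=\mu_{k_n}(t)=K_n(t-s_n).
\end{gather*}
Then $s_n<s_n'<s_{n+1}$, and $I_n\subset[0,1)$ has length at most $2^{-n}$. Only consecutive intervals meet, and $I_n\cap I_{n+1}=[s_{n+1},s'_{n+1}]$.

The $n$-th wave lives on $I_n$ and has the form $c_n(t)\,e_{k_n}(1+b)$, where $c_n>0$ solves $\dot c_n=-a\eta_n^2c_n$ and $b\in\mathcal A(I_n)$ is small. It satisfies \eqref{eq} when the sidebands $b_m$ satisfy
\begin{equation}\label{side}
\dot b_m=-r_{n,m}b_m+\big(V(1+b)\big)_m,\qquad
r_{n,m}=a\big((\mu_m+\eta_n)^2-\eta_n^2\big).
\end{equation}

\section{The Sideband Equations}

Let $M\ge1$ be a constant, to be fixed in terms of $\Lambda$ at the beginning of Section 4, and set
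\[
N=100M^6,\qquad L=42\Lambda N .
\]
In this section we consider one pair $(n,m)$ at a time, and we write $r,\mu,\eta,K$ for $r_{n,m},\mu_m,\eta_n,K_n$.

Since $\eta\ge0$ on $I_n$, the set $\{t\in I_n: r(t)<0\}$ is the set where the convex function $|\mu+\eta|-\eta$ is negative. It is therefore an interval. We denote its endpoints by $t_-\le t_+$, with $t_-=t_+=s_n$ if it is empty. Put
\[
\ell_-=\int_{s_n}^{t_-}r\dd t,\qquad \ell_+=-\int_{t_-}^{t_+}r\dd t,\qquad
E(t)=\exp\int_{t_-}^t r(s)\dd s .
\]
The function $E$ solves the adjoint equation $\dot E=rE$. On $I_n$ it is nondecreasing up to $t_-$, nonincreasing on $[t_-,t_+]$, and nondecreasing after $t_+$.

\begin{definition}
The pair $(n,m)$ is called critical if $\ell_->L$ and $\ell_+>L$. For a critical pair we define the probability density
\[
\pi_{n,m}(t)=\frac{E(t)\,\mathbf 1_{[s_n,t_+]}(t)}{\int_{s_n}^{t_+}E(s)\dd s}.
\]
\end{definition}

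A pair $(n,0)$ is never critical. The next lemma shows that only the critical pairs impose a condition on the source in \eqref{side}. We allow the source to be a measure, because the individual waves will have jumps.

\begin{lemma}\label{lem:green}
For each $(n,m)$ there is a linear map $G_{n,m}$, from the finite complex measures $\nu$ on $I_n$ with no atom at $s_n$ to the Borel functions on $I_n$, such that
\[
\sup_{I_n}|G_{n,m}\nu|\le e^L|\nu|(I_n).
\]
If $(n,m)$ is not critical, or if it is critical and $\int\pi_{n,m}\dd\nu=0$, then $b=G_{n,m}\nu$ satisfies
\begin{equation}\label{ode}
b(t)=b(s_n)-\int_{s_n}^t r(s)b(s)\dd s+\nu((s_n,t]),\qquad t\in I_n .
\end{equation}
\end{lemma}

\begin{proof}
Let $Q(t)=\int_{(s_n,t]}E\dd\nu$. Both
\[
b^-=Q/E\qquad\text{and}\qquad b^+=(Q-Q(t_+))/E
\]
solve \eqref{ode}. If $\ell_+\le L$, then $E(s)\le e^LE(t)$ whenever $s\le t$, and we take $G_{n,m}\nu=b^-$. If $\ell_-\le L<\ell_+$, then $E(s)\le e^LE(t)$ whenever $s$ lies between $t$ and $t_+$, and we take $b^+$.

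If the pair is critical, we take $b^-$ for $t<t_-$ and $b^+$ for $t\ge t_-$. By the monotonicity properties of $E$, this function is bounded by $|\nu|(I_n)$. The condition $\int\pi_{n,m}\dd\nu=0$ says that $Q(t_+)=0$, in which case $b^-=b^+$.
\end{proof}

We next describe the densities $\pi_{n,m}$.

\begin{lemma}\label{lem:crit}
Let $(n,m)$ be critical, with $m=(p,q)$. Write $\tau=t-t_-$ and $\eta_*=\eta(t_-)$. Then $\eta_*>0$, and there is $\alpha>0$ such that one of the following holds:
\[
\text{type I:}\quad \alpha=-p,\ \ \mu=-\alpha\tau;\qquad\quad
\text{type II:}\quad \alpha=p+2K,\ \ \mu=\alpha\tau-2\eta .
\]
With $w=(\alpha\eta_*)^{-1/2}$ we have
\begin{equation}\label{scales}
K+\alpha\le \eta_*^3/N,\qquad (K+\alpha)w\le N^{-1/2}\eta_*,
\end{equation}
\begin{equation}\label{gauss}
\pi_{n,m}(t)\le \frac{e^{3\Lambda/2}}{w}\exp\Big(-\frac{\tau^2}{3\Lambda w^2}\Big)\le e^{3\Lambda/2}K^2 .
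\end{equation}
Moreover $|m|\ge2^n$.
\end{lemma}

\begin{proof}
Since $\ell_\pm>0$, we have $s_n<t_-<t_+$. Hence $\eta_*>0$ and $r(t_-)=0$. The affine functions $-\mu$ and $\mu+2\eta$ have sum $2\eta$ and product $-r/a$, so both are positive on $(t_-,t_+)$. One of them vanishes at $t_-$, and thus equals $\alpha\tau$ with $\alpha>0$. This gives the two types, and in both cases
\[
r=-a\,\alpha\,\tau\, g(\tau),\qquad g(\tau)=2\eta-\alpha\tau=2\eta_*+(2K-\alpha)\tau .
\]
Note that $t_--s_n=\eta_*/K$, and that $g(\tau)\ge0$ for $t\in[s_n,t_+]$.

If $\alpha\le4K$, integration over $[s_n,t_-]$ gives
\[
L<\ell_-\le\Lambda\,\frac{\alpha\eta_*^3(K+\alpha)}{3K^3}\le\frac{125\Lambda}{3}\,\frac{\alpha\eta_*^3}{(K+\alpha)^2}.
\]
If $\alpha>4K$, then $\alpha-2K\ge\frac25(K+\alpha)$, and integration up to the zero of $g$ gives
\[
L<\ell_+\le\frac{4\Lambda}{3}\,\frac{\alpha\eta_*^3}{(\alpha-2K)^2}\le\frac{25\Lambda}{3}\,\frac{\alpha\eta_*^3}{(K+\alpha)^2}.
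\]
In both cases $\alpha\eta_*^3\ge N(K+\alpha)^2$, which implies \eqref{scales}.

For $t\in[s_n,t_+]$,
\[
-\log E(t)\ge\frac{\alpha}{\Lambda}\int_0^\tau y\,g(y)\dd y
=\frac{\alpha\tau^2}{3\Lambda}\big(\eta_*+g(\tau)\big)\ge\frac{\tau^2}{3\Lambda w^2}.
\]
By \eqref{scales}, the interval $[t_--w,t_-]$ is contained in $[s_n,t_-]$, and $g\le3\eta_*$ on it. Thus $E\ge e^{-3\Lambda/2}$ there, and $\int_{s_n}^{t_+}E\dd t\ge we^{-3\Lambda/2}$. This proves the first inequality in \eqref{gauss}. The second follows from $w^{-2}=\alpha\eta_*\le\eta_*^4\le K^4$.

Finally, in type I the number $p+q=\mu(1)=p(1-t_-)$ is a nonzero integer, so $|p|\ge(1-t_-)^{-1}\ge2^n$. In type II we have $|m|\ge|\mu(t_-)|=2\eta_*\ge K^{1/3}\ge2^n$.
\end{proof}

We define the \emph{window} of a critical pair to be the interval
\[
J_{n,m}=\{t\in I_n:\ |t-t_-|\le Mw\}.
\]
For a real potential the modes $m$ and $-m$ are conjugate, so their windows have to be considered together. The following lemma is proved in the Appendix.

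\begin{lemma}\label{lem:sep}
If $(n,m)$ and $(n',m')$ are distinct critical pairs with $m'=\pm m$, then
\[
\operatorname{dist}(J_{n,m},J_{n',m'})\ge|m|^{-2/3}.
\]
\end{lemma}

\section{The interpolation approach to the orthogonality conditions}

We look for the potential in the form
\begin{equation}\label{Vphi}
V=V_0+U-a(D\varphi)^2,\qquad U=-\partial_t\varphi-aD^2\varphi ,
\end{equation}
where $\varphi$ is analytic. This form will allow us in Section 6 to exchange the potential for a drift. The aim of the present section is to prescribe all the averages $\int\pi_{n,m}U_m\dd t$.

Fix once and for all a real function $\psi$ with $\int_\R\psi=1$ whose Fourier transform belongs to $C_c^\infty((-1,1))$. It is a Schwartz function, it extends to an entire function, and
\begin{equation}\label{PW}
|\psi(t)|\le C(1+|t|)^{-2}e^{|\operatorname{Im}t|},\qquad t\in\C .
\end{equation}
The constants in \eqref{gauss} do not depend on $M$. We can therefore fix $M$, depending only on $\Lambda$, so that every critical pair satisfies
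\begin{equation}\label{tail}
(\|\psi\|_{L^1}+2)\int_{I_n\setminus J_{n,m}}\pi_{n,m}\dd t\le\frac14 .
\end{equation}
From now on $C$ denotes constants that depend only on $\Lambda$. In particular they do not depend on $n$, $m$, $\kappa$, $R$ or $V_0$.

\begin{proposition}\label{prop:interp}
Let $m=(p,q)\ne0$, let $\Gamma$ be the set of critical pairs of the form $(n,m)$ or $(n,-m)$, and write $Pf=-\dot f+a\mu_m^2f$ on $\R$. There is a linear map which associates with each $\xi\in\ell^\infty(\Gamma)$ an entire function $f$ such that
\begin{equation}\label{moments}
\int\pi_\iota\,Pf\dd t=\xi_\iota\qquad\text{for all }\iota\in\Gamma,
\end{equation}
\begin{equation}\label{fbounds}
\sup_\R\big(|Pf|+|\mu_mf|\big)\le C|\xi|_\infty,\qquad
|f(t)|\le C|\xi|_\infty\, e^{C|m|^{2/3}|\operatorname{Im}t|}\quad(t\in\C).
\end{equation}
\end{proposition}

\begin{proof}
We first solve \eqref{moments} approximately. Write $\mu=\mu_m$. By Lemma \ref{lem:sep}, the open neighbourhoods of radius $\frac12|m|^{-2/3}$ of the windows $J_\iota$, $\iota\in\Gamma$, are disjoint. Let $g$ be equal to $\xi_\iota$ on the neighbourhood of $J_\iota$ and to $0$ elsewhere, and put
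\[
\Phi(t)=\int_t^\infty\exp\Big(-\int_t^s a\mu^2\Big)g(s)\dd s,\qquad
\omega(t)=\mu(t)^2+|p|^{2/3}.
\]
Since $m\ne0$, we have $\omega\ge1$. For $y\ge0$,
\[
\int_t^{t+y}\mu^2=y\Big(\mu(t)^2+\mu(t)py+\frac{p^2y^2}{3}\Big)\ge\frac{\mu(t)^2y+p^2y^3}{16}.
\]
It follows that
\begin{equation}\label{Phi}
|\Phi(t)|\le C|\xi|_\infty/\omega(t).
\end{equation}
Moreover $P\Phi=g$ almost everywhere, so $\Phi$ is Lipschitz.

Let $\lambda\in(0,1]$, $h=\lambda|m|^{-2/3}$, $\psi_h=h^{-1}\psi(\cdot/h)$ and $f=\psi_h*\Phi$. By \eqref{PW} and \eqref{Phi}, $f$ is entire and $|f(t)|\le C|\xi|_\infty e^{|\operatorname{Im}t|/h}$. For real $t$,
\[
Pf(t)=\psi_h*g(t)+\int\psi_h(t-s)\big[a(t)\mu(t)^2-a(s)\mu(s)^2\big]\Phi(s)\dd s .
\]
Put $y=|m|^{2/3}|t-s|$. From $|\mu(t)-\mu(s)|\le|p|^{1/3}y$ and $2|\mu(s)||p|^{1/3}\le\omega(s)$ we obtain
\[
|a(t)\mu(t)^2-a(s)\mu(s)^2|\le\Lambda\,\omega(s)(2y+y^2),\qquad |\mu(t)|\le\omega(s)(1+y).
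\]
Together with \eqref{Phi}, these inequalities give
\[
\sup_\R|Pf-\psi_h*g|\le C\lambda|\xi|_\infty,\qquad \sup_\R|\mu f|\le C|\xi|_\infty .
\]
For $t\in J_\iota$ we also have
\[
|\psi_h*g(t)-\xi_\iota|\le2|\xi|_\infty\int_{|y|\ge1/(2\lambda)}|\psi(y)|\dd y\le C\lambda|\xi|_\infty .
\]
We can thus fix $\lambda$, depending only on $\Lambda$, so that
\[
|Pf-\xi_\iota|\le\tfrac14|\xi|_\infty\ \text{ on }J_\iota,\qquad
|Pf-\xi_\iota|\le(\|\psi\|_{L^1}+2)|\xi|_\infty\ \text{ on }\R .
\]
Then \eqref{fbounds} holds. By \eqref{tail}, the linear operator $T\xi=(\int\pi_\iota Pf\dd t)_{\iota\in\Gamma}$ on $\ell^\infty(\Gamma)$ satisfies $\|T-\mathrm{Id}\|\le\frac12$. Hence it has an inverse of norm at most $2$, and it remains to apply the construction to $T^{-1}\xi$ in place of $\xi$.
\end{proof}

Given an integer $n_0\ge0$, let $\mathcal X$ be the Banach space of complex families $\xi=(\xi_{n,m})$ which vanish unless $(n,m)$ is critical and $n\ge n_0$, with norm
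\[
\|\xi\|=\sum_me^{R|m|}\sup_n|\xi_{n,m}| .
\]

\begin{corollary}\label{cor:phi}
There is a real-linear map which associates with each $\xi\in\mathcal X$ a function $\varphi$, holomorphic on $\C\times S_R$, periodic in $z$ and real on $\R\times\T^2$, such that $U=-\partial_t\varphi-aD^2\varphi$ satisfies
\[
\|\varphi\|+\|D\varphi\|+\|U\|\le C\|\xi\|,\qquad
\int\pi_{n,m}U_m\dd t=\xi_{n,m}\quad\text{for all critical }(n,m).
\]
\end{corollary}

\begin{proof}
Choose one element $m$ of each pair $\{m,-m\}$, $m\neq0$. Let $\varphi_m$ be the function given by Proposition \ref{prop:interp} for the data $\xi_{n,m}$ at $(n,m)$ and $\overline{\xi_{n,-m}}$ at $(n,-m)$. Put $\varphi_{-m}(t)=\overline{\varphi_m(\bar t)}$ and $\varphi=\sum_{m\ne0}\varphi_me_m$. By \eqref{fbounds}, and since $|m|^{2/3}=o(|m|)$, the series converges locally uniformly on $\C\times S_R$. For real $t$ we have $U_m=P\varphi_m$ and $U_{-m}=\overline{U_m}$. The assertions now follow from \eqref{moments} and \eqref{fbounds}.
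\end{proof}

\section{A system of overlapping waves}

The wave of index $n+1$ is introduced at time $s_{n+1}$, and the wave of index $n$ is removed at time $s'_{n+1}$. At each of these times the other wave jumps, so that the sum stays continuous. We will arrange that at both times the ratio of the smaller amplitude to the larger one is
\[
\varepsilon_n=\exp\Big(-\frac12\int_{s_{n+1}}^{s'_{n+1}}a\,(\eta_n^2-\eta_{n+1}^2)\dd t\Big).
\]
The next lemma shows that the jumps are small in the analytic norm.

\begin{lemma}\label{lem:gamma}
The quantity $\gamma=\sum_{n\ge0}K_{n+1}^2\,\varepsilon_n\,e^{R(|k_n|+|k_{n+1}|)}$ tends to $0$ as $\kappa\to\infty$.
\end{lemma}

\begin{proof}
The integral of $\eta_{n+1}^2$ over $[s_{n+1},s'_{n+1}]$ equals $1/3$, while that of $\eta_n^2$ is at least $K_n^24^{-n-1}K_{n+1}^{-2/3}=\kappa^{1/3}K_n/64$. Hence
\[
\varepsilon_n\le\exp\Big(\frac\Lambda6-\frac{\kappa^{1/3}K_n}{128\Lambda}\Big).
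\]
Since $|k_n|+|k_{n+1}|\le130K_n$, we get $\gamma\le C\sum_nK_n^2e^{-K_n}$ for large $\kappa$.
\end{proof}

Let $\mathcal B$ be the Banach space of sequences $b=(b^n)_{n\ge n_0}$, $b^n\in\mathcal A(I_n)$, with norm $\|b\|=\sum_n\|b^n\|_{I_n}$. Given $(\xi,b)\in\mathcal X\times\mathcal B$, define $\varphi$ by Corollary \ref{cor:phi} and $V$ by \eqref{Vphi}. For $n\ge n_0$ put
\begin{align*}
j^n&=\varepsilon_{n-1}\,e_{k_{n-1}-k_n}\big(1+b^{n-1}(s'_n)\big)\,\delta_{s'_n}
-\varepsilon_n\,e_{k_{n+1}-k_n}\big(1+b^{n+1}(s_{n+1})\big)\,\delta_{s_{n+1}},\\
\nu^n&=V(1+b^n)\dd t+j^n .
\end{align*}
Here $\delta_s$ is the Dirac mass at time $s$, and the first term of $j^n$ is omitted for $n=n_0$. The Fourier coefficients $\nu^n_m$ are finite measures on $I_n$ with no atoms at the endpoints. The system to be solved is
\begin{equation}\label{system}
b^n_m=G_{n,m}\nu^n_m\ \text{ for all }(n,m),\qquad
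\int\pi_{n,m}\dd\nu^n_m=0\ \text{ for critical }(n,m),
\end{equation}
where $n\ge n_0$ throughout.

\begin{proposition}\label{prop:fix}
For every sufficiently small $\delta>0$ one can choose $n_0$ and $\kappa$ so that \eqref{system} has a solution with $\|\xi\|\le\delta$ and $\|b\|\le\frac12$, and so that $\gamma\le1$. If $V_0=0$, one can take $n_0=0$.
\end{proposition}

\begin{proof}
The solutions of \eqref{system} are the fixed points of the map $(\xi,b)\mapsto(\tilde\xi,\tilde b)$ defined by $\tilde b^n_m=G_{n,m}\nu^n_m$ and, for critical pairs, by $\tilde\xi_{n,m}=\xi_{n,m}-\int\pi_{n,m}\dd\nu^n_m$. By Corollary \ref{cor:phi}, the contribution of $U$ cancels $\xi_{n,m}$, so that
\begin{equation}\label{xitilde}
\tilde\xi_{n,m}=-\int\pi_{n,m}\big(V_0-a(D\varphi)^2+Vb^n\big)_m\dd t-\int\pi_{n,m}\dd j^n_m .
\end{equation}
Put
\[
v_0=\|V_0\|,\qquad \tau_0=2^{-n_0},\qquad \beta=\sum_{|m|\ge2^{n_0}}e^{R|m|}\sup_{[0,1]}|(V_0)_m| .
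\]
Consider points with $\|\xi\|\le\delta\le1$ and $\|b\|\le\delta'\le1$, and let $\Delta$ denote the difference of a quantity at two such points. By Corollary \ref{cor:phi},
\begin{gather*}
\|a(D\varphi)^2\|\le C\delta^2,\qquad \|\Delta(a(D\varphi)^2)\|\le C\delta\|\Delta\xi\|,\\
\|V\|\le v_0+C\delta,\qquad \|\Delta V\|\le C\|\Delta\xi\|.
\end{gather*}
By the definition of $\gamma$,
\[
\sum_{n,m}K_n^2e^{R|m|}|j^n_m|(I_n)\le4\gamma,\qquad
\sum_{n,m}K_n^2e^{R|m|}|\Delta j^n_m|(I_n)\le2\gamma\|\Delta b\| .
\]
In the first integral of \eqref{xitilde} we use that $\pi_{n,m}$ is a probability density and that $|m|\ge2^{n_0}$, by Lemma \ref{lem:crit}. In the second we use \eqref{gauss}. For $\tilde b$ we use Lemma \ref{lem:green} and $\sum_{n\ge n_0}|I_n|\le2\tau_0$. We obtain a constant $C_0\ge1$, depending only on $\Lambda$, such that
\begin{align*}
\|\tilde\xi\|&\le\beta+C_0\big(\delta^2+(v_0+\delta)\delta'+\gamma\big),\\
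\|\tilde b\|&\le C_0\big(\tau_0(v_0+\delta)+\gamma\big),\\
\|\Delta\tilde\xi\|&\le C_0(\delta+\delta')\|\Delta\xi\|+C_0(v_0+\delta+\gamma)\|\Delta b\|,\\
\|\Delta\tilde b\|&\le C_0\tau_0\|\Delta\xi\|+C_0\big(\tau_0(v_0+\delta)+\gamma\big)\|\Delta b\| .
\end{align*}

Let $\delta\le1/(100C_0^2)$. Choose $n_0$ so that $\beta\le\delta/2$ and $\tau_0v_0^2\le\delta^2$. If $V_0=0$, then $n_0=0$ will do. Next choose $\kappa$, by Lemma \ref{lem:gamma}, so that $\gamma\le\tau_0\delta^2$. Finally set $\delta'=2C_0\tau_0(v_0+\delta)$. Then
\[
\tau_0(v_0+\delta)\le2\delta,\qquad \tau_0(v_0+\delta)^2\le4\delta^2,\qquad \delta'\le4C_0\delta\le\tfrac12 .
\]
The first two estimates give $\|\tilde\xi\|\le\delta/2+10C_0^2\delta^2\le\delta$ and $\|\tilde b\|\le\delta'$. The last two give
\[
4C_0\tau_0\|\Delta\tilde\xi\|+\|\Delta\tilde b\|
\le\big(\tfrac14+21C_0^2\delta\big)\big(4C_0\tau_0\|\Delta\xi\|+\|\Delta b\|\big).
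\]
The map is therefore a contraction of the closed set $\{\|\xi\|\le\delta,\ \|b\|\le\delta'\}$ for the norm $4C_0\tau_0\|\xi\|+\|b\|$, and it has a fixed point.
\end{proof}

Adding up the waves, we arrive at our main result on the torus.

\begin{theorem}\label{th:main}
Let $R,\epsilon>0$ and let Assumptions \textbf{A} and \textbf{V} hold. There exist $t_0\in[0,1)$ and a function $\varphi$, holomorphic on $\C\times S_R$, periodic in $z$ and real on $\R\times\T^2$, with the following properties. The potential
\[
V=V_0-\partial_t\varphi-aD^2\varphi-a(D\varphi)^2
\]
satisfies $\|V-V_0\|+\|D\varphi\|\le\epsilon$, and \eqref{eq} has a real solution $u\in C^\infty([t_0,1]\times\T^2)\cap\mathcal A([t_0,1])$ such that
\[
u(t_0,0)>0,\qquad u(1,\cdot)\equiv0 .
\]
All the derivatives of $u$ vanish at $t=1$. If $V_0=0$, one can take $t_0=0$.
\end{theorem}

\begin{proof}
Take the solution of \eqref{system} given by Proposition \ref{prop:fix}. By Corollary \ref{cor:phi}, $\|V-V_0\|+\|D\varphi\|\le C\delta$, which is at most $\epsilon$ if $\delta$ is small. By Lemma \ref{lem:green}, each $b^n_m$ solves \eqref{ode} with source $\nu^n_m$. Thus $b^n$ solves \eqref{side} on $I_n$, apart from the jumps prescribed by $j^n$.

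Let $t_0=s_{n_0}$, and define $c_n$ on $I_n$ by
\[
\dot c_n=-a\eta_n^2c_n,\qquad c_{n_0}(t_0)=1,\qquad c_{n+1}(s_{n+1})=\varepsilon_nc_n(s_{n+1}).
\]
The definition of $\varepsilon_n$ gives $c_n(s'_{n+1})=\varepsilon_nc_{n+1}(s'_{n+1})$. Set
\[
u^n=c_ne_{k_n}(1+b^n),\qquad u=\sum_{n\ge n_0}\mathbf 1_{[s_n,s'_{n+1})}u^n\quad\text{on }[t_0,1].
\]
In particular $u(1,\cdot)=0$. The jump of $u^n$ at $s_{n+1}$ is
\[
-\varepsilon_nc_n(s_{n+1})\,e_{k_{n+1}}\big(1+b^{n+1}(s_{n+1})\big)=-u^{n+1}(s_{n+1}),
\]
which cancels the arrival of $u^{n+1}$. The jump of $u^{n+1}$ at $s'_{n+1}$ is
\[
\varepsilon_nc_{n+1}(s'_{n+1})\,e_{k_n}\big(1+b^n(s'_{n+1})\big)=u^n(s'_{n+1}),
\]
which cancels the removal of $u^n$. Hence every coefficient $u_m$ is locally absolutely continuous on $[t_0,1)$ and satisfies $\dot u_m=-a\mu_m^2u_m+(Vu)_m$ almost everywhere.

Since $\gamma\le1$, we have $\varepsilon_n\le1$, and therefore $c_n\le\varepsilon_{n-1}$ on $I_n$ for $n>n_0$. It follows that $\|u^n\|_{I_n}\le2\varepsilon_{n-1}e^{R|k_n|}$, which is summable in $n$. Consequently $u\in\mathcal A([t_0,1])$, and its coefficients are continuous at $t=1$ as well. Thus $u$ and all its $z$-derivatives are continuous on $[t_0,1]\times\T^2$, and \eqref{eq} holds there in integrated form. As $a$ and $V$ are smooth, repeated differentiation of \eqref{eq} shows that $u$ is $C^\infty$ and that all its derivatives vanish at $t=1$.

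Finally $V$ is real, so $\operatorname{Re}u$ is also a solution, and $\operatorname{Re}u(t_0,0)\ge1-\|b\|>0$.
\end{proof}

\begin{remark}\label{rem:dense}
Let $a\equiv1$. Every real potential $V_0$ that is analytic on a neighbourhood of $[0,1]\times\T^2$ satisfies Assumption \textbf{V} for small $R$, and $V$ is then analytic on the same neighbourhood. This is the approximation property stated in the Introduction.
\end{remark}

\section{Non-uniqueness for hypoelliptic diffusions}

Throughout this section we apply Theorem \ref{th:main} with $V_0=0$ and $t_0=0$. We first pass from periodic solutions to decaying ones, by conjugating with a Gaussian as in the classical Appell transformation.

\begin{theorem}\label{th:kolm}
For every $\epsilon>0$ there is a real-valued, real-analytic function $W$ on $(-1,\infty)\times\R^2$, with $|W|\le\epsilon$ on $[0,1]\times\R^2$, such that \eqref{kolm} has a real solution $f\in C^\infty([0,1]\times\R^2)$ satisfying
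\[
f(0,\cdot)\not\equiv0,\qquad f(1,\cdot)\equiv0 .
\]
On $[0,1]\times\R^2$, every $(x,v)$-derivative of $W$ is bounded, and $f$ and all its derivatives are $O(e^{-c(x^2+v^2)})$ for some $c>0$.
\end{theorem}

\begin{proof}
Write $s=1+t$. The function
\[
\mathcal G=s^{-2}\exp\Big(-\frac{v^2}{s}+\frac{3xv}{s^2}-\frac{3x^2}{s^3}\Big)
\]
is a multiple of Kolmogorov's fundamental solution. It solves \eqref{kolm} with $W=0$, and the quadratic form in its exponent is negative definite. A product $f=\mathcal G\tilde f$ solves \eqref{kolm} if and only if
\[
Y\tilde f=\partial_v^2\tilde f+W\tilde f,\qquad
Y=\partial_t+v\,\partial_x+\Big(\frac{4v}{s}-\frac{6x}{s^2}\Big)\partial_v .
\]
Define $\zeta=(\zeta_1,\zeta_2)$ by
\[
\zeta_2=\frac{v}{s^2}-\frac{2x}{s^3},\qquad \zeta_1=\frac vs-\frac{3x}{s^2}-\zeta_2 .
\]
Direct differentiation gives $Y\zeta=0$ and $\partial_v\zeta=s^{-2}(t,1)$. Hence $\tilde f=u(t,\zeta)$ satisfies $Y\tilde f=(\partial_tu)(t,\zeta)$ and $\partial_v^2\tilde f=s^{-4}(D^2u)(t,\zeta)$.

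Apply Theorem \ref{th:main} with $a(t)=(1+t)^{-4}$. The formula for $V$, with this expression for $a$, defines a real-analytic function for $t>-1$. We take $W=V(t,\zeta)$ and $f=\mathcal G\,u(t,\zeta)$. Then $f(0,0,0)=u(0,0)>0$ and $f(1,\cdot)\equiv0$. The bounds hold because $\zeta$ is linear in $(x,v)$, while $u$ and $V$ are smooth and periodic.
\end{proof}

\begin{remark}
Multiplying $f(t,x_1,v_1)$ by $\prod_{i=2}^d\mathcal G(t,x_i,v_i)$ gives the same conclusion for $\partial_t+v\cdot\nabla_x-\Delta_v$ on $\R^d\times\R^d$, for every $d\ge1$.
\end{remark}

We now turn to diffusion processes. If $u$ and $\varphi$ are given by Theorem \ref{th:main}, then $\rho=e^\varphi u$ solves the Fokker--Planck equation
\begin{equation}\label{FP}
\partial_t\rho=a\big(D^2\rho-D(F\rho)\big),\qquad F=2D\varphi .
\end{equation}
Indeed $D^2\rho-D(F\rho)=e^\varphi\big(D^2u-(D^2\varphi+(D\varphi)^2)u\big)$, and $\partial_t\rho=e^\varphi(\partial_tu+u\,\partial_t\varphi)$.

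We shall use the usual duality between the forward and backward equations. Let $Z$ solve a stochastic differential equation with smooth coefficients on a torus, with generator $\mathcal L_t$, and let $g$ be smooth. Then $h(t,z)=\E[g(Z_T)\mid Z_t=z]$ is smooth and solves $\partial_th+\mathcal L_th=0$; no ellipticity is needed for this, see \cite{Ku}. For any smooth solution of $\partial_t\rho=\mathcal L_t^*\rho$, the integral $\int\rho h\dd z$ is therefore constant in time, that is,
\begin{equation}\label{dual}
\int\rho(0,z)\,\E[g(Z_T)\mid Z_0=z]\dd z=\int\rho(T,z)g(z)\dd z .
\end{equation}

\begin{theorem}\label{th:sde}
Let $\sigma(t)=(t,1)$ and let $B$ be a real Brownian motion. For every $\epsilon>0$ there is a real-analytic function $F:\R\times\T^2\to\R$, with $|F|\le\epsilon$ on $[0,1]\times\T^2$, such that for the equation
\[
\mathrm dZ_t=\sigma(t)\big(F(t,Z_t)\dd t+\sqrt2\dd B_t\big)
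\]
on $\T^2$, two different strictly positive real-analytic densities of $Z_0$ give the same law of $Z_1$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{th:main} with $a\equiv1$ and $\epsilon/2$. The generator of $Z$ is $D^2+FD$, so \eqref{FP} is its forward equation. The right-hand side of \eqref{dual} vanishes for $T=1$. Taking $g=1$ shows that $\rho(0,\cdot)$ has integral zero. For small $c>0$, the functions $(2\pi)^{-2}\pm c\rho(0,\cdot)$ are thus different positive analytic probability densities, and by \eqref{dual} they give the same law at time $1$.
\end{proof}

To obtain a time-homogeneous example, we let time be read from a clock that runs at a random positive speed. Recall that $\mathcal L=X_1^2+X_2^2+X_0$ satisfies the parabolic H\"ormander condition if the smallest Lie algebra that contains $X_1,X_2$ and is stable under bracketing with $X_0$ spans every tangent space. Both $\mathcal L$ and $\partial_t-\mathcal L$ are then hypoelliptic, also after adding a constant \cite{H1}.

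\begin{theorem}\label{th:aut}
There are real-analytic vector fields $X_0,X_1,X_2$ on $\T^4$, satisfying the parabolic H\"ormander condition, such that the Markov semigroup $(P_t)$ generated by $\mathcal L=X_1^2+X_2^2+X_0$ has the following properties.
\begin{enumerate}
\item[(i)] Two different smooth positive initial densities give the same law at every time $t\ge\pi/6$.
\item[(ii)] For some smooth real function $g$, the map $t\mapsto\int g\,P_tg$ is not real-analytic on $(0,\infty)$.
\item[(iii)] The generalized eigenfunctions of $\mathcal L$ do not span a dense subspace of $L^2(\T^4)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem \ref{th:main} with $a(t)=(4-t^2)^{-1/2}$, and let $\rho$ and $F$ be as in \eqref{FP}. We use coordinates $(\theta,y,z)\in\T\times\T\times\T^2$. Since $F$ is analytic on all of $\R\times\T^2$, the function $\bar F(\theta,z)=F(2\sin\theta,z)$ is analytic on $\T^3$. Put $H=2\sin\theta\,\partial_{z_1}+\partial_{z_2}$ and
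\[
X_1=\partial_y,\qquad X_2=\sqrt{2+\cos y}\;H,\qquad X_0=(2+\cos y)(\partial_\theta+\bar FH).
\]

Let $\mathcal M$ be the $C^\infty(\T^4)$-module generated by the Lie algebra in H\"ormander's condition. It is closed under brackets, and it contains $\partial_y$ and $H$. The brackets $[X_1,X_0]$ and $[X_1,[X_1,X_0]]$ are the multiples of $\partial_\theta+\bar FH$ by $-\sin y$ and $-\cos y$. Hence $\partial_\theta\in\mathcal M$. Next, $[\partial_\theta,H]=2\cos\theta\,\partial_{z_1}$ and $[\partial_\theta,[\partial_\theta,H]]=-2\sin\theta\,\partial_{z_1}$. Hence $\partial_{z_1}\in\mathcal M$, and then $\partial_{z_2}\in\mathcal M$. The condition is verified.

Set $\bar\rho(\theta,z)=\rho(2\sin\theta,z)$ for $0\le\theta\le\pi/6$, and $\bar\rho=0$ for $\theta>\pi/6$. This function is smooth on $[0,\infty)\times\T^2$, because $\rho$ is flat at $t=1$. Since $2\cos\theta\;a(2\sin\theta)=1$ on $[0,\pi/6]$, equation \eqref{FP} becomes
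\begin{equation}\label{rhobar}
\partial_\theta\bar\rho=H^2\bar\rho-H(\bar F\bar\rho).
\end{equation}
Choose $\chi_0\in C_c^\infty((0,\pi/6))$ with $\chi_0\bar\rho\not\equiv0$, and define for $\theta\in\R$
\[
\chi(t,\theta,y)=\E\Big[\chi_0\Big(\theta-\int_0^t\big(2+\cos(y+\sqrt2B_s)\big)\dd s\Big)\Big].
\]
This function is smooth and solves $\partial_t\chi=\partial_y^2\chi-(2+\cos y)\partial_\theta\chi$. As $2+\cos y\ge1$, it vanishes for $\theta\le t+\min\operatorname{supp}\chi_0$. The product $\varsigma=\chi\bar\rho$ therefore vanishes for $\theta$ near $0$ and for $\theta\ge\pi/6$, so it defines a smooth function on $[0,\infty)\times\T^4$. By \eqref{rhobar},
\begin{align*}
\mathcal L^*\varsigma&=\partial_y^2\varsigma+(2+\cos y)\big(H^2\varsigma-H(\bar F\varsigma)-\partial_\theta\varsigma\big)\\
&=\bar\rho\,\big(\partial_y^2\chi-(2+\cos y)\partial_\theta\chi\big)=\partial_t\varsigma .
\end{align*}
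Moreover $\varsigma_0=\varsigma(0,\cdot)\not\equiv0$, whereas $\varsigma(t,\cdot)\equiv0$ for $t\ge\pi/6$. By \eqref{dual},
\begin{equation}\label{orth}
\int_{\T^4}\varsigma_0\,P_tg=0\qquad\text{for all smooth $g$ and all }t\ge\pi/6 .
\end{equation}

Property (i) follows as in Theorem \ref{th:sde}, with the densities $(2\pi)^{-4}\pm c\varsigma_0$. For (ii) take $g=\varsigma_0$: the integral is positive for small $t$ and zero for $t\ge\pi/6$. For (iii), a generalized eigenfunction is smooth by hypoellipticity, and it lies in a finite-dimensional $\mathcal L$-invariant space of smooth functions. On this space $P_1=e^{\mathcal L}$ is invertible. By \eqref{orth}, every generalized eigenfunction is thus orthogonal to $\varsigma_0$.
\end{proof}

\begin{remark}
The function $\varphi$ is entire in time, and the width $R$ of its strip of analyticity in space is arbitrary, but $\varphi$ depends on $R$. The construction does not decide whether the coefficients can be taken entire in all variables, or whether the potential in \eqref{kolm} can be taken independent of time.
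\end{remark}

\section{Appendix}

This Appendix contains the proof that the windows attached to the modes $\pm m$ are separated.

\begin{proof}[Proof of Lemma \ref{lem:sep}]
We first record some consequences of \eqref{scales} for a single critical pair $(n,m)$, $m=(p,q)$, in the notation of Lemma \ref{lem:crit}. Since $|p|\le2(K_n+\alpha)$ and $N\ge100$,
\begin{equation}\label{A1}
|p|^{1/3}\le\eta_*/3,\qquad K_n^{1/3}<\eta_* .
\end{equation}
As $t_-=s_n+\eta_*/K_n$, the second inequality shows that
\begin{equation}\label{A2}
s'_n<t_-\le s'_{n+1}.
\end{equation}
On $J_{n,m}$ we have $(K_n+\alpha)|\tau|\le MN^{-1/2}\eta_*\le\eta_*/10$. In type I we have in addition $|\mu_m|\le M\alpha w\le MN^{-1/6}\alpha^{1/3}$ there, because $\eta_*^3\ge N\alpha$. In type II, $-\mu_m=2\eta_*+(2K_n-\alpha)\tau$. Therefore, on $J_{n,m}$,
\begin{equation}\label{A3}
0.9\,\eta_*\le\eta_n\le1.1\,\eta_*,\qquad
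\begin{cases}
|\mu_m|\le|p|^{1/3}&\text{in type I},\\
1.8\,\eta_*\le-\mu_m\le2.2\,\eta_*&\text{in type II}.
\end{cases}
\end{equation}

Now let $(n',m')$ be another critical pair with $m'=\pm m$, and let $\eta_*'$ be its value of $\eta_*$. Suppose that $t\in J_{n,m}$, $t'\in J_{n',m'}$ and $|t-t'|<|m|^{-2/3}$. By \eqref{A1},
\begin{equation}\label{A4}
|\mu_m(t)-\mu_m(t')|\le|p|^{1/3}\le\tfrac13\min(\eta_*,\eta_*').
\end{equation}
We derive a contradiction in each of three cases.

\emph{Both pairs are of type I.} The first coordinates of $m$ and $m'$ are then negative, so $m'=m$ and $n'\ne n$. For both pairs, $t_-$ is the unique zero of $\mu_m$. This contradicts \eqref{A2}.

\emph{The types differ.} We may assume that $(n,m)$ is of type I. Then \eqref{A3} and \eqref{A4} give
\[
1.8\,\eta_*'\le|\mu_m(t')|\le2|p|^{1/3}\le\eta_*',
\]
which is impossible.

\emph{Both pairs are of type II.} By \eqref{A3} and \eqref{A4}, $\mu_m(t')\le-1.4\,\eta_*$. Since $\mu_{m'}(t')$ is also negative, $m'=m$. Hence $n\ne n'$, and by symmetry we may assume $n<n'$. From $1.4\,\eta_*\le-\mu_m(t')\le2.2\,\eta_*'$ and \eqref{A3} we get
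\begin{equation}\label{A5}
\eta_{n'}(t')\ge\tfrac12\eta_n(t).
\end{equation}
Put $d=\kappa^{-2/9}2^{-n'}\le2^{-n'-10}$, and note that $K_{n'}^{-2/3}\le K_{n'}^{-2/9}\le d$. Since $|m|\ge|\mu_m(t')|\ge K_{n'}^{1/3}$, we have $|t-t'|\le d$. As $t'\ge s_{n'}$ and $t\le s'_{n+1}\le s'_{n'}$, it follows that
\[
t\ge s_{n'}-d,\qquad t'\le s_{n'}+2d .
\]
On the other hand,
\[
s'_{n'-1}=s_{n'}-2^{-n'}+16K_{n'}^{-2/3}<s_{n'}-d\le t\le s'_{n+1},
\]
which forces $n=n'-1$. Thus
\[
\eta_n(t)\ge K_n(2^{-n'}-d)\ge1023\,K_nd,\qquad \eta_{n'}(t')\le2K_{n'}d=128\,K_nd ,
\]
and this contradicts \eqref{A5}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} S. Agmon and L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, \emph{Comm. Pure Appl. Math.} 20 (1967), 207--229.

\bibitem{Ba} H. Bahouri, Non prolongement unique des solutions d'op\'erateurs ``somme de carr\'es'', \emph{Ann. Inst. Fourier} 36 (1986), no. 4, 137--155.

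\bibitem{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} 19 (1969), no. 1, 277--304.

\bibitem{CXX} X.-D. Cao, C.-J. Xu and Y. Xu, Backward uniqueness for coupled ultraparabolic operators and an application to jerk-driven control models, arXiv:2605.26993 (2026).

\bibitem{H1} L. H\"ormander, Hypoelliptic second order differential equations, \emph{Acta Math.} 119 (1967), 147--171.

\bibitem{H2} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators II}, Springer, 1983.

\bibitem{Ko} A. Kolmogorov, Zuf\"allige Bewegungen (zur Theorie der Brownschen Bewegung), \emph{Ann. of Math.} 35 (1934), 116--117.

\bibitem{Ku} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{Lin} X.-B. Lin, Using Melnikov's method to solve Silnikov's problems, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 116 (1990), 295--325.

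\bibitem{LM} J.-L. Lions and B. Malgrange, Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques, \emph{Math. Scand.} 8 (1960), 277--286.

\bibitem{Mi} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, \emph{Arch. Rational Mech. Anal.} 54 (1974), 105--117.

\bibitem{Pl} A. Pli\'s, A smooth linear elliptic differential equation without any solution in a sphere, \emph{Comm. Pure Appl. Math.} 14 (1961), 599--617.

\bibitem{Ro} K. Rowan, Superexponential dissipation enhancement on $\mathbb T^d$, arXiv:2509.02081 (2025).

\bibitem{WZ} W. Wang and L. Zhang, Backward uniqueness of Kolmogorov operators, \emph{Methods Appl. Anal.} 20 (2013), 79--88; arXiv:1210.7393.

\end{thebibliography}

\end{document}
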